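# The sharp pseudorandomness threshold for triangle and cycle removal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohayakawa, Rödl, Schacht and Skokan proved the triangle removal lemma for subgraphs of $(p,\beta)$-jumbled graphs with $\beta=o(p^3n)$, and conjectured that $\beta=o(p^2n)$ suffices. We disprove this conjecture and show that $p^3n$ is the exact order of the threshold. More generally, we determine the threshold for cycles of every length $\ell$. It is $p^{1+2/(2\ell-5)}n$ for odd $\ell$ and, for the coloured removal lemma, $p^{1+1/(\ell-3)}n$ for even $\ell$. For odd cycles the same threshold governs stability. We also show that the exponent 3 is optimal in Roth's theorem relative to Fourier-pseudorandom subsets of $\mathbb Z_N$. The positive results use Gowers's Hahn–Banach method. The matching examples come from quadratic reciprocity for polynomials.

## 1. Introduction

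Let $0<p\le 1$. A graph $\Gamma$ on $n$ vertices is **$(p,\beta)$-jumbled** if
$$\big|e(X,Y)-p|X||Y|\big|\le\beta\sqrt{|X||Y|}\qquad\text{for all }X,Y\subseteq V(\Gamma),$$
where $e(X,Y)$ counts adjacent pairs in $X\times Y$. An **$(n,d,\lambda)$-graph** is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have modulus at most $\lambda$. By the expander mixing lemma, it is $(d/n,\lambda)$-jumbled.

### Previous results

Kohayakawa, Rödl, Schacht and Skokan [KRSS] proved the following. If $\beta=o(p^3n)$, then every subgraph of $\Gamma$ with $o(p^3n^3)$ triangles can be made triangle-free by deleting $o(pn^2)$ edges. The known obstruction was Alon's triangle-free graph [A], which has $\beta=O(p^2n)$.

It was conjectured in [KRSS] that $\beta=o(p^2n)$ suffices. Conlon, Fox and Zhao [CFZ] conjectured the contrary; see [ABSS, §1.2] for a discussion. The question is Problem 3.3 in Conlon's 2026 survey [C2]. That survey also lists the corresponding question for triangle stability as open. Turán's theorem for triangles is known to hold already at exponent 2 [SSV].

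For longer cycles, [CFZ] proved counting and removal lemmas when $\beta=o(p^kn)$, where

- $k=2$ for $\ell=4$;
- $k=1+1/(\ell-3)$ for odd $\ell\ge5$;
- $k=1+1/(\ell-4)$ for even $\ell\ge6$.

For odd $\ell$, the $C_\ell$-free graphs of Alon and Kahale [AK] have exponent $1+1/(\ell-2)$. Later odd-cycle removal lemmas [CFSZ, Pa, Z] assume that there are $O((pn)^{\ell-1})$ closed walks of length $\ell-1$. An eigenvalue bound supplies this hypothesis at the exponent $1+1/(\ell-3)$ of [CFZ].

### New results

Define
$$k_\ell=\begin{cases}1+\dfrac{2}{2\ell-5}&\text{if $\ell\ge3$ is odd},\\[2mm] 1+\dfrac1{\ell-3}&\text{if $\ell\ge4$ is even}.\end{cases}$$

| $\ell$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| exponent previously known to suffice | 3 | 2 | 3/2 | 3/2 | 5/4 | 5/4 |
| obstruction from [A, AK] | 2 | | 4/3 | | 6/5 | |
| exact exponent $k_\ell$ | **3** | **2** | **7/5** | **4/3** | **11/9** | **6/5** |

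Given graphs $G_1,\dots,G_\ell$ on one vertex set, a **cycle of $(G_1,\dots,G_\ell)$** is a sequence of distinct vertices $x_1,\dots,x_\ell$ with $x_ix_{i+1}\in E(G_i)$ for all $i$. Indices are taken modulo $\ell$. Taking all the $G_i$ equal gives the usual uncoloured setting.

**Theorem 1.** For every $\ell\ge3$ and $\varepsilon>0$ there are $\delta,c>0$ such that every $(p,\beta)$-jumbled graph $\Gamma$ on $n$ vertices with $\beta\le cp^{k_\ell}n$ has the following properties.

(a) *Removal.* If $G_1,\dots,G_\ell\subseteq\Gamma$ have at most $\delta p^\ell n^\ell$ cycles, then all these cycles can be destroyed by deleting at most $\varepsilon pn^2$ edges from each $G_i$.

(b) *Stability.* If $\ell$ is odd, then every $C_\ell$-free subgraph of $\Gamma$ with at least $(\frac12-\delta)e(\Gamma)$ edges can be made bipartite by deleting at most $\varepsilon pn^2$ edges.

This improves the known exponent for every $\ell\ge5$. The next theorem shows that it is sharp for every $\ell\ge3$, up to the value of $c$.

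**Theorem 2.** Fix $\ell\ge3$. For each of (a) and (b) there is a sequence of $(n,d,\lambda)$-graphs $\Gamma$ with the stated property, and with
$$p=d/n\to0,\qquad \lambda=O(\sqrt d),\qquad \lambda=O(p^{k_\ell}n).$$

(a) There are $(n,d/2,o(d))$-graphs $G_1,\dots,G_\ell\subseteq\Gamma$ with $o(p^\ell n^\ell)$ cycles, such that destroying all these cycles requires deleting at least $pn^2/(4\ell)$ edges from some $G_i$. If $\ell$ is odd, all the $G_i$ are equal.

(b) If $\ell$ is odd, $\Gamma$ contains a $C_\ell$-free $(n,(\frac12+o(1))d,o(d))$-graph. Making this subgraph bipartite requires deleting at least $(\frac18-o(1))pn^2$ edges.

For $\ell=3$, part (a) disproves the conjecture of [KRSS] and answers [C2, Problem 3.3]. Part (b) answers the stability question. In particular, Turán's theorem and its stability version have different thresholds in pseudorandom graphs. For even $\ell$, we claim sharpness only in the coloured setting.

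It was also proved in [KRSS] that Roth's theorem holds relative to a set of density $p$ whose nontrivial Fourier coefficients are $o(p^3N)$; see also [CFZ, Corollary 1.3]. This exponent cannot be lowered either.

**Theorem 3.** For all large $N$ there are sets $A\subseteq B\subseteq\mathbb Z_N$, with $p=|B|/N=N^{-1/5+o(1)}$, such that
$$\max_{\xi\ne0}\Big|\sum_{x\in B}e^{2\pi i\xi x/N}\Big|\le p^{3-o(1)}N,$$
while $|A|\ge|B|/200$ and $A$ contains no nontrivial three-term arithmetic progression.

### Method

Gowers [G] proves decomposition theorems as follows; a similar argument was found independently in [RTTV]. If a decomposition does not exist, the Hahn–Banach theorem gives a separating function $\phi$ that is bounded in an algebra norm. Polynomials in $\phi$ are then bounded too, and testing the pseudorandom majorant against one of them gives a contradiction.

We apply this with the polynomial $\phi^2$. If the majorant has discrepancy $\gamma$, we obtain an $L^2$-bounded model with error $O(\sqrt\gamma)$. This square root is what produces the exponents $k_\ell$.

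Models bounded in $L^2$ were used by Helfgott and de Roton [HR] (see also [Pr]), and our Cauchy–Schwarz step is related to the Stein–Tomas restriction argument. Schatten norms were used to count cycles in sparse graphs by Pascadi [Pa].

## 2. A counting lemma from the Hahn–Banach theorem

### Norms

Let $V$ be a finite set with the uniform probability measure. A **kernel** is a function $f:V\times V\to\mathbb R$. Write $\langle f,g\rangle=\mathbb E fg$ and $\|f\|_2^2=\langle f,f\rangle$, and set
$$\|f\|_\square=\max_{X,Y\subseteq V}|\langle f,1_{X\times Y}\rangle|.$$

Let $\mathcal K$ be the set of kernels $(x,y)\mapsto a_x\cdot b_y$, where the $a_x$ and $b_y$ are Euclidean vectors of length at most 1. Put $\|f\|_{\mathcal K}=\max_{\phi\in\mathcal K}\langle f,\phi\rangle$. Grothendieck's inequality (see [AN]) gives
$$\|f\|_\square\le\|f\|_{\mathcal K}\le8\|f\|_\square. \tag{1}$$

The set $\mathcal K$ is symmetric and compact, and taking direct sums shows that it is convex. It is therefore the unit ball of the dual norm $\|\cdot\|^*$. Taking tensor products shows that $\mathcal K$ is closed under pointwise multiplication. Thus $\|\cdot\|^*$ is an *algebra norm* in the sense of [G]:
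$$\|\phi\phi'\|^*\le\|\phi\|^*\|\phi'\|^*,\qquad\|1\|^*=1.$$

A kernel acts on $L^2(V)$ by $(fv)(x)=\mathbb E_yf(x,y)v(y)$. Let $\|f\|_{\rm op}$ be its operator norm, and let $\|f\|_{S_j}$ be the $\ell^j$-norm of its singular values. Define
$$t(f_1,\dots,f_\ell)=\mathbb E_{x_1,\dots,x_\ell}\prod_{i=1}^\ell f_i(x_i,x_{i+1}).$$
This is the trace of the product of the corresponding operators. We use four standard facts.

- **(S1)** $\|f\|_{S_j}\le\|f\|_{S_2}=\|f\|_2$ for $j\ge2$.
- **(S2)** $\|f\|_{S_j}^j\le\|f\|_{\rm op}^{j-i}\|f\|_{S_i}^i$ for $j\ge i$.
- **(S3)** $|t(f_1,\dots,f_\ell)|\le\prod_i\|f_i\|_{S_\ell}$. This is Hölder's inequality for Schatten norms.
- **(S4)** If $m$ is even and $0\le f\le\nu$ pointwise, then $\|f\|_{S_m}\le\|\nu\|_{S_m}$. This holds because $\|f\|_{S_m}^m=t(f,f^{T},\dots,f,f^{T})$.

### The model

**Lemma 4.** Suppose that $0\le f\le\nu$ and $\|\nu-1\|_{\mathcal K}\le\gamma$, where $0<\gamma\le1$. Then $f=u+h$ with $\|u\|_2\le2$ and $\|h\|_{\mathcal K}\le2\sqrt\gamma$.

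*Proof.* The set of all such sums $u+h$ is a compact convex neighbourhood of 0. Suppose that $f$ lies outside it. By the Hahn–Banach theorem there is $\phi$ with $\langle f,\phi\rangle>1$ and $\langle u+h,\phi\rangle\le1$ for all admissible $u,h$. Hence $\|\phi\|_2\le\frac12$ and $\|\phi\|^*\le1/(2\sqrt\gamma)$. By the algebra property,
$$\langle\nu,\phi^2\rangle=\|\phi\|_2^2+\langle\nu-1,\phi^2\rangle\le\tfrac14+\gamma(\|\phi\|^*)^2\le\tfrac12.$$
Since $\mathbb E\nu\le2$, the Cauchy–Schwarz inequality gives
$$1<\langle f,\phi\rangle^2\le\langle\nu,|\phi|\rangle^2\le(\mathbb E\nu)\langle\nu,\phi^2\rangle\le1,$$
a contradiction. ∎

The next lemma is a standard form of Grothendieck factorization. The idea of passing from discrepancy to eigenvalues by deleting a few vertices appears in [ACHKRS].

**Lemma 5.** For every kernel $h$ and every $\eta>0$ there is $U\subseteq V$ with $|U|\ge(1-\eta)|V|$ and $\|h1_{U\times U}\|_{\rm op}\le2\|h\|_{\mathcal K}/\eta$.

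*Proof.* For a weight $w:V\to[0,\infty)$ with $\mathbb Ew=1$ and vectors $a_x,b_x$, consider
$$\Phi=\|h\|_{\mathcal K}\,\mathbb E_x\,w(x)(|a_x|^2+|b_x|^2)-\mathbb E_{x,y}\,h(x,y)\,a_x\cdot b_y .$$
This is affine in $w$ and linear in the Gram matrix of the vectors. For any choice of vectors, we can make $\Phi\ge0$ by concentrating $w$ at a point where $|a_x|^2+|b_x|^2$ is largest.

Apply the minimax theorem to the set of weights and the set of Gram matrices of trace at most 1. It gives a single $w$ for which $\Phi\ge0$ for all these matrices, and hence, by homogeneity, for all choices of vectors.

Let $U=\{x:w(x)\le1/\eta\}$. Markov's inequality gives $|U|\ge(1-\eta)|V|$. If $a,b$ are real functions supported on $U$ with $\mathbb Ea^2=\mathbb Eb^2=1$, then $\Phi\ge0$ gives $\mathbb E\,h(x,y)a(x)b(y)\le2\|h\|_{\mathcal K}/\eta$. ∎

**Theorem 6 (counting lemma).** For every $\ell\ge3$ and $\theta>0$ there is $\delta>0$ with the following property. Let $0<p\le1$. Suppose that, for $1\le i\le\ell$,
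$$0\le f_i\le\nu_i\le1/p,\qquad0\le g_i\le1,\qquad\|\nu_i-1\|_\square\le\delta p^{k_\ell-1},\qquad\|f_i-g_i\|_\square\le\delta.$$
Then $t(f_1,\dots,f_\ell)\ge t(g_1,\dots,g_\ell)-\theta$.

*Proof.* Implied constants depend only on $\ell$ and $\theta$. Assume $\delta\le1/8$ and put $\gamma=8\delta p^{k_\ell-1}$. By (1) and Lemma 4, we can write $f_i=u_i+h_i$ with $\|u_i\|_2\le2$ and $\|h_i\|_{\mathcal K}\le2\sqrt\gamma$.

Apply Lemma 5 with $\eta=\theta/(6\ell^2)$ to each of the $3\ell$ kernels $\nu_i-1$, $h_i$ and $f_i-g_i$. Let $U$ be the intersection of the resulting sets, so that $|V\setminus U|\le\theta|V|/(2\ell)$. A prime will denote multiplication by $1_{U\times U}$, which increases neither the operator norm nor the $L^2$ norm.

Fix $i$ and drop it from the notation. We have
$$\|(\nu-1)'\|_{\rm op}=O(\gamma),\qquad\|h'\|_{\rm op}=O(\gamma^{1/2}),\qquad\|f'-g'\|_{\rm op}=O(\delta).$$
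Let $m\ge2$ be the largest even integer less than $\ell$. For both parities of $\ell$,
$$\frac{\ell-m}{2}+(m-2)=\frac1{k_\ell-1}\ge\frac12. \tag{2}$$

Since $\|\nu-1\|_2^2\le\mathbb E\nu^2+1\le3/p$, fact (S2) gives $\|(\nu-1)'\|_{S_m}^m=O(\gamma^{m-2}/p)$. By (S1) and (S4),
$$\|h'\|_{S_m}\le\|u'\|_{S_m}+\|f'\|_{S_m}\le2+\|\nu'\|_{S_m}\le3+\|(\nu-1)'\|_{S_m}.$$
Using (S2) again, and then (2), we get
$$\|h'\|_{S_\ell}^\ell=O\Big(\gamma^{(\ell-m)/2}\big(1+\gamma^{m-2}/p\big)\Big)=O\Big(\gamma^{1/2}+\gamma^{1/(k_\ell-1)}/p\Big)=O(\delta^{1/2}).$$

The kernel $u'-g'=(f'-g')-h'$ has $L^2$ norm at most 3 and operator norm $O(\delta^{1/2})$. As $\ell\ge3$, fact (S2) gives $\|u'-g'\|_{S_\ell}^\ell=O(\delta^{1/2})$. Therefore
$$\|f_i'-g_i'\|_{S_\ell}=O(\delta^{1/(2\ell)})\qquad\text{for every }i.$$

We also have $\|g_i'\|_{S_\ell}\le1$. Multilinearity and (S3) now show that $|t(f_1',\dots,f_\ell')-t(g_1',\dots,g_\ell')|\le\theta/2$ when $\delta$ is small enough.

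Finally, $t(f_1,\dots,f_\ell)\ge t(f_1',\dots,f_\ell')$ because $f_i\ge0$. Also $t(g_1',\dots,g_\ell')\ge t(g_1,\dots,g_\ell)-\theta/2$, because $0\le g_i\le1$ and a random $\ell$-tuple meets $V\setminus U$ with probability at most $\theta/2$. ∎

## 3. Proof of Theorem 1

We use the following published results.

**Dense model theorem** (a special case of [G, Theorem 4.3]). For every $\eta>0$ there is $c'>0$ such that the following holds for any norm whose dual is an algebra norm. If $0\le f\le\mu$, $\mathbb E\mu\le1$ and $\|\mu-1\|\le c'$, then $\|f-g\|\le\eta$ for some $g$ with $0\le g\le2$.

**Weak regularity** [FK]. Every kernel with values in $[0,2]$ is within $\eta$ in cut norm of a kernel that is constant on the cells $X\times Y$ of a partition of $V$ into $O_\eta(1)$ parts.

**Dense removal** ([AS], applied to directed $\ell$-cycles on $V\times\mathbb Z_\ell$). For every $\varepsilon_1>0$ there is $\delta_1>0$ such that, if $E_i\subseteq V^2$ and $t(1_{E_1},\dots,1_{E_\ell})\le\delta_1$, then this count can be made zero by deleting at most $\varepsilon_1|V|^2$ pairs from each $E_i$.

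**Dense stability** (the Erdős–Simonovits theorem [S] combined with the graph removal lemma). For odd $\ell$ and $\varepsilon_2>0$ there is $\delta_2>0$ such that, for large $n$, every $n$-vertex graph with at least $(\frac14-\delta_2)n^2$ edges and at most $\delta_2n^\ell$ copies of $C_\ell$ can be made bipartite by deleting at most $\varepsilon_2n^2$ edges.

Let $\Gamma$ be $(p,\beta)$-jumbled with $\beta\le cp^{k_\ell}n$, and let $G_1,\dots,G_\ell\subseteq\Gamma$. Put $\nu=1_\Gamma/p$ and $f_i=1_{G_i}/p$. Then
$$\|\nu-1\|_\square\le cp^{k_\ell-1}\le c.$$
Taking $X=Y$ to be a single vertex in the definition of jumbledness shows that $n\ge1/c$. For a partition $\Pi$ of $V$, let $f_\Pi$ be the kernel obtained by averaging $f$ over each cell.

**Lemma 7.** For every $\zeta>0$ there is $M=M(\ell,\zeta)$ such that the following holds whenever $\delta$ and $c$ are small enough in terms of $\ell$ and $\zeta$. If $(G_1,\dots,G_\ell)$ has at most $\delta p^\ell n^\ell$ cycles, then there is a partition $\Pi$ into at most $M$ parts for which the kernels $g_i=\min\{(f_i)_\Pi,1\}$ satisfy
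$$\|f_i-g_i\|_\square\le\zeta,\qquad t(g_1,\dots,g_\ell)\le\zeta.$$

*Proof.* Let $\delta_0\le\zeta$ be a constant that works in Theorem 6 for $\theta=\zeta/(3\ell^\ell)$, and assume $c\le\delta_0$.

Apply the dense model theorem, with the norm $\|\cdot\|_{\mathcal K}$, to $f_i/(1+c)\le\nu/(1+c)$. For small $c$, it shows that $f_i$ is within $\delta_0/8$ in cut norm of a kernel with values in $[0,2]$. Apply weak regularity to these kernels and take a common refinement $\Pi$. It has at most $M(\ell,\zeta)$ parts, and each $f_i$ is within $\delta_0/4$ of a kernel constant on its cells.

Averaging over cells does not increase the cut norm, so $\|f_i-(f_i)_\Pi\|_\square\le\delta_0/2$. Each cell contributes at most $c$ to $\mathbb E((f_i)_\Pi-1)_+$. Hence $\|f_i-g_i\|_\square\le\delta_0$, provided that $M^2c\le\delta_0/2$.

Let $t^*$ denote the contribution to $t$ from tuples of distinct vertices. By assumption, $t^*(f_1,\dots,f_\ell)\le\delta$. Assign each vertex independently and uniformly to one of $\ell$ classes $V_1,\dots,V_\ell$. Restricting to a rectangle does not increase the cut norm, so Theorem 6 applies to the kernels $f_i1_{V_i\times V_{i+1}}\le\nu$ and $g_i1_{V_i\times V_{i+1}}$. Taking expectations over the assignment gives
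$$\ell^{-\ell}\,t^*(f_1,\dots,f_\ell)\ge\ell^{-\ell}\,t^*(g_1,\dots,g_\ell)-\theta.$$
Thus $t(g_1,\dots,g_\ell)\le\delta+\ell^\ell\theta+\ell^2/n\le\zeta$ for small $\delta$ and $c$. ∎

*Proof of Theorem 1(a).* Assume $\varepsilon<1$. Put $\tau=\varepsilon/4$ and $\varepsilon_1=\varepsilon/(4\ell)$, and take $\delta_1$ from dense removal. Apply Lemma 7 with $\zeta=\tau^\ell\delta_1$. The sets $E_i=\{g_i\ge\tau\}$ are unions of cells and satisfy $t(1_{E_1},\dots,1_{E_\ell})\le\delta_1$. Delete at most $\varepsilon_1n^2$ pairs from each $E_i$ to make this count zero.

Call a cell *$i$-good* if it lies in $E_i$ and less than a $1/\ell$ fraction of its pairs were deleted from $E_i$. There are no parts $X_1,\dots,X_\ell$ with $X_i\times X_{i+1}$ being $i$-good for every $i$. Otherwise, independent random points $x_i\in X_i$ would avoid all the deleted pairs with positive probability.

Delete from $G_i$ each edge that has an orientation lying in a cell that is not $i$-good. This destroys all cycles.

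The cells outside $E_i$ contribute at most $\tau$ to $\mathbb Ef_i$. The remaining cells that are not $i$-good have total measure at most $\ell\varepsilon_1$, so they contribute at most $\ell\varepsilon_1+M^2c$. For small $c$, we have therefore deleted at most $(\tau+\ell\varepsilon_1+M^2c)pn^2\le\varepsilon pn^2$ edges from $G_i$. ∎

*Proof of Theorem 1(b).* Take $\delta_2$ from dense stability with $\varepsilon_2=\varepsilon/8$, and put $\tau=\min\{\delta_2,\varepsilon/4\}$. Apply Lemma 7, with small $\zeta$, to $\ell$ copies of the given subgraph $G$. Write $f=1_G/p$. The resulting kernel $g$ is symmetric, and $\mathbb Eg\ge(\frac12-\delta)(1-c)-\zeta$.

Let $H$ be the graph of pairs $x\ne y$ with $g(x,y)\ge\tau$. Then $2e(H)/n^2\ge\mathbb Eg-\tau-1/n$, and $H$ has at most $\zeta\tau^{-\ell}n^\ell$ copies of $C_\ell$. For small $\zeta,\delta,c$, dense stability gives a partition $V=X\cup Y$ with at most $\varepsilon n^2/8$ edges of $H$ inside the parts. Consequently
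$$\langle f,1_{X\times X}+1_{Y\times Y}\rangle\le2\zeta+\tau+\varepsilon/4+1/n\le\varepsilon.$$
So $G$ has at most $\varepsilon pn^2$ edges inside the parts. ∎

## 4. The construction: proof of Theorem 2

The proof of Lemma 4 suggests where to look. Its inequalities should be nearly tight when $\phi^2$ is proportional to $\nu$, that is, when $\phi$ is a multiple of a $\pm1$ signing of the host graph. We construct a signing in which the product of the signs around almost every $\ell$-cycle is $+1$.

### A reciprocity law

Let $r=2$ if $\ell$ is odd and $r=1$ if $\ell$ is even. Then $r\ell$ is even and
$$\frac1{k_\ell-1}=\ell-2-\frac1r. \tag{3}$$
Let $q\equiv1\pmod4$ be a prime power. Put $Q=q^r$ and $K=\mathbb F_Q$. Let $\chi$ be the quadratic character of $K$, and let $\operatorname{Tr}$ and $\operatorname{Nm}$ be the trace and norm from $K$ to $\mathbb F_q$.

Let $\mathcal P$ be the space of polynomials in $\mathbb F_q[X]$ of degree at most $r\ell-2$. The vertex set $V$ is the dual space of $\mathcal P$, so
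$$n=|V|=Q^\ell/q.$$

Let $\mathcal D$ be the set of monic irreducible polynomials of degree $r$ over $\mathbb F_q$. Its size is $q$ or $(q^2-q)/2$, so $Q/4\le|\mathcal D|\le Q$. For each $D\in\mathcal D$ fix a root $\theta_D\in K$. For $z\in K$, define a linear functional on $\mathbb F_q[X]$ by
$$L_{D,z}(F)=\operatorname{Tr}\Big(\frac{z\,F(\theta_D)}{D'(\theta_D)}\Big),$$
where $D'$ is the derivative of $D$. Let $v(D,z)\in V$ be the restriction of $L_{D,z}$ to $\mathcal P$. The map $z\mapsto v(D,z)$ is $\mathbb F_q$-linear. (For $r=1$ its images are the lines in moment-curve directions, as in Wenger's graphs [W].)

**Lemma 8.** Let $D_1,\dots,D_j\in\mathcal D$ be distinct, and suppose that $\sum_{i=1}^jv(D_i,z_i)=0$.

(i) If $j<\ell$, then every $z_i$ is zero.

(ii) If $j=\ell$ and every $z_i$ is nonzero, then $\prod_i\chi(z_i)=1$.

*Proof.* Write $\theta_i=\theta_{D_i}$ and $P_i=\prod_{k\ne i}D_k$, so that $P_i(\theta_i)\ne0$. The functional $L=\sum_iL_{D_i,z_i}$ vanishes on $\mathcal P$. For every polynomial $R$ of degree less than $r$,
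$$L(RP_i)=\operatorname{Tr}\Big(\frac{z_iP_i(\theta_i)R(\theta_i)}{D_i'(\theta_i)}\Big). \tag{4}$$
As $R$ varies, $R(\theta_i)$ ranges over all of $K$.

If $j<\ell$, then $\deg(RP_i)\le rj-1\le r\ell-2$. So (4) vanishes for every $R$. The trace form is nondegenerate, so $z_i=0$. This proves (i).

Now let $j=\ell$, and put $\kappa=L(X^{r\ell-1})\in\mathbb F_q$. Let $R_{r-1}$ be the coefficient of $X^{r-1}$ in $R$. Since $P_i$ is monic of degree $r(\ell-1)$, we have $L(RP_i)=\kappa R_{r-1}$. Moreover,
$$R_{r-1}=\operatorname{Tr}\big(R(\theta_i)/D_i'(\theta_i)\big).$$
This is trivial for $r=1$. For $r=2$, the right side equals $(R(\theta_i)-R(\theta_i^q))/(\theta_i-\theta_i^q)=R_1$. Comparing with (4) and using nondegeneracy again, we obtain
$$z_i\prod_{k\ne i}D_k(\theta_i)=\kappa\qquad(1\le i\le\ell). \tag{5}$$
In particular, $\kappa\ne0$.

The element $\rho_{ik}=\operatorname{Nm}(D_k(\theta_i))\in\mathbb F_q^\times$ is the product of $\theta-\theta'$ over all roots $\theta$ of $D_i$ and $\theta'$ of $D_k$. Hence $\rho_{ki}=\pm\rho_{ik}$. Taking norms in (5) and multiplying over $i$ gives
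$$\operatorname{Nm}(z_1\cdots z_\ell)=\pm\,\kappa^{r\ell}\prod_{i<k}\rho_{ik}^{-2}.$$
This is a square in $\mathbb F_q$, because $r\ell$ is even and $q\equiv1\pmod4$. Finally, $z^{(Q-1)/2}=\operatorname{Nm}(z)^{(q-1)/2}$ for all $z\in K$, so $z_1\cdots z_\ell$ is a square in $K$. ∎

Since $\ell\ge3$, part (i) shows that the elements $v(D,z)$ with $z\ne0$ are nonzero and pairwise distinct.

### The graphs and their eigenvalues

Fix a prime $s>\ell$, and let $q\to\infty$ through even powers of $s$. For the rest of this section, implied constants depend only on $\ell$ and $s$. Let $\operatorname{tr}:\mathbb F_q\to\mathbb F_s$ be the absolute trace, and put
$$\tau_D(z)=\operatorname{tr}L_{D,z}(X^{r\ell-1}).$$
This is additive in $z$.

Let $I$ be either $\mathbb F_s$ or $\{1,-1\}$. Define
$$S=\{v(D,z):D\in\mathcal D,\ z\in K^\times,\ \tau_D(z)\in I\}.$$
Split $S$ into $S^+$ and $S^-$ according to the sign of $\chi(z)$. All three sets are symmetric, since $I=-I$ and $\chi(-1)=1$. Let $\Gamma$, $G^+$ and $G^-$ be their Cayley graphs on $V$.

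We use $I=\mathbb F_s$ for part (a) and $I=\{1,-1\}$ for part (b). The second choice borrows Kopparty's trace condition [K]; compare also [C1].

**Lemma 9.** For either choice of $I$, the graph $\Gamma$ is an $(n,d,\lambda)$-graph with $d=\Theta(Q^2)$ and $\lambda=O(Q)$. Each of $G^+$ and $G^-$ is regular of degree $d/2+O(Q^{3/2})$, and its nontrivial eigenvalues are $O(Q^{3/2})$.

*Proof.* Let $\psi(x)=e^{2\pi i\operatorname{tr}(x)/s}$. The characters of $V$ are $v\mapsto\psi(v(F))$ for $F\in\mathcal P$. Expand
$$1_I(u)=\sum_{j\in\mathbb F_s}w_je^{2\pi iju/s},\qquad w_0=|I|/s,\quad|w_j|\le1,$$
and put $F_j=F+jX^{r\ell-1}$. The additive character $z\mapsto\psi(L_{D,z}(F_j))$ of $K$ is trivial exactly when $D\mid F_j$. So the eigenvalue of $\Gamma$ at $F$ is
$$\sum_jw_j\sum_{D}\sum_{z\ne0}\psi(L_{D,z}(F_j))=\sum_jw_j\Big(Q\cdot\#\{D\in\mathcal D:D\mid F_j\}-|\mathcal D|\Big).$$
Unless $F=0$ and $j=0$, the polynomial $F_j$ is nonzero and has degree less than $r\ell$. It then has fewer than $\ell$ divisors in $\mathcal D$. Hence $d=w_0Q|\mathcal D|+O(Q)$, and all other eigenvalues are $O(Q)$.

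The difference between the eigenvalues of $G^+$ and $G^-$ at $F$ is
$$\sum_jw_j\sum_D\sum_{z\ne0}\chi(z)\psi(L_{D,z}(F_j)).$$
Each inner sum is either zero or a Gauss sum of modulus $\sqrt Q$. So the difference is $O(Q^{3/2})$ for every $F$, including $F=0$. The two eigenvalues add up to that of $\Gamma$, and the lemma follows. ∎

By (3),
$$p=d/n=\Theta\big(Q^{2-\ell+1/r}\big)=\Theta\big(Q^{-1/(k_\ell-1)}\big).$$
Thus $p\to0$ and $p^{k_\ell}n=p^{k_\ell-1}d=\Theta(Q)$. This gives $\lambda=O(\sqrt d)$ and $\lambda=O(p^{k_\ell}n)$, as Theorem 2 requires.

### Failure of removal

*Proof of Theorem 2(a).* Take $I=\mathbb F_s$. Then $G^+$ and $G^-$ both have degree exactly $d/2$. Choose signs $\sigma_1,\dots,\sigma_\ell$ with product $-1$, taking all of them to be $-1$ if $\ell$ is odd. Put $G_i=G^{\sigma_i}$.

*There are few cycles.* A closed walk whose $i$th edge lies in $G_i$ is determined by its first vertex and a solution of
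$$\sum_{i=1}^\ell v(D_i,z_i)=0,\qquad\chi(z_i)=\sigma_i.$$
By Lemma 8(ii), the $D_i$ are not all distinct. Group the indices into $j<\ell$ classes according to the value of $D_i$. By linearity and Lemma 8(i),
$$\text{the $z_i$ in each class sum to zero.} \tag{6}$$
For a given partition of the indices there are thus at most $|\mathcal D|^jQ^{\ell-j}\le Q^\ell$ solutions. The number of closed walks, and hence of cycles, is
$$O(nQ^\ell)=O(Q^{2\ell}/q)=O(p^\ell n^\ell/q).$$

*The cycles cannot be removed cheaply.* For large $Q$ there are distinct $y_1,\dots,y_\ell\in K$ with $\chi(y_{i+1}-y_i)=\sigma_i$ for all $i$ modulo $\ell$. To see this, choose $y_1,\dots,y_{\ell-1}$ greedily. By the parameters of the Paley graph, at least $(Q-5)/4$ elements satisfy the two conditions on $y_\ell$, so one of them is unused.

Now choose $x\in V$, $D\in\mathcal D$ and a nonzero square $u\in K$ independently and uniformly. The vertices $x_i=x+v(D,uy_i)$ form a cycle of $(G_1,\dots,G_\ell)$. For each $i$, the edge $x_ix_{i+1}$ is uniformly distributed on $E(G_i)$.

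If fewer than $e(G_i)/\ell=pn^2/(4\ell)$ edges are deleted from each $G_i$, this random cycle therefore survives with positive probability. ∎

Taking $g_i=1/2$, this example also shows that the exponent in Theorem 6 is sharp.

For triangles, the example has $n=q^5$ and $d=(q^2-1)(q^2-q)/2$, and we can take $\lambda=(3q^2+q)/2=(12+o(1))p^3n$.

### Failure of stability

*Proof of Theorem 2(b).* Let $\ell$ be odd, and take $I=\{1,-1\}$. Suppose that $G^-$ has a closed walk of length $\ell$. The product of its signs is $-1$, so (6) holds as before.

Some class has odd size. Let $D$ be its polynomial, and apply $\tau_D$ to the relation (6) for that class. We find that a sum of an odd number of terms $\pm1$, with at most $\ell$ terms, vanishes modulo $s$. This is impossible because $s>\ell$. Hence $G^-$ is $C_\ell$-free.

By Lemma 9, $G^-$ is an $(n,d',\lambda')$-graph with $d'=(\frac12+o(1))d$ and $\lambda'=o(d)$. Every cut in such a graph has at most $(d'+\lambda')n/4$ edges. So making $G^-$ bipartite requires deleting at least $(d'-\lambda')n/4=(\frac18-o(1))pn^2$ edges. ∎

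## 5. Roth's theorem: proof of Theorem 3

By the prime number theorem for progressions, for large $N$ there is a prime $q\equiv1\pmod4$ with $32q^5\le N\le64q^5$. Use the notation of Lemma 8 with $\ell=3$. Then $K=\mathbb F_{q^2}$ and $V\cong\mathbb F_q^5$. Let $\psi(x)=e^{2\pi ix/q}$.

**Step 1: a progression-free set in $V$.** By Behrend's theorem [B], there is a set $E\subseteq K$ of size $q^{2-o(1)}$ with no nontrivial three-term progression. For example, identify $K$ additively with $\mathbb F_q^2$ and take the product of two Behrend subsets of $\{1,\dots,(q-1)/2\}$.

Independently for each $D\in\mathcal D$, let $T_D=a_DE+b_D$, where $(a_D,b_D)$ is uniform in $K^\times\times K$. Define
$$B_0=\{v(D,z):D\in\mathcal D,\ z\in T_D\setminus\{0\}\},\qquad A_0=\{v(D,z)\in B_0:\chi(z)=-1\}.$$
Then $|B_0|=(1+o(1))|\mathcal D||E|=q^{4-o(1)}$. The size $|A_0|$ is a sum of $|\mathcal D|$ independent variables in $[0,|E|]$, each with mean $(\frac12+o(1))|E|$. By Chebyshev's inequality, $|A_0|=(\frac12+o(1))|B_0|$ with probability $1-o(1)$.

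Suppose that three elements of $A_0$ form a progression, so that
$$v(D_1,z_1)+v(D_2,-2z_2)+v(D_3,z_3)=0.$$
Every element of $\mathbb F_q$ is a square in $K$, so $\chi(-2z_2)=-1$. Lemma 8(ii) rules out three distinct $D_i$. Lemma 8(i) rules out exactly two distinct $D_i$, since the one occurring once would have $z_i=0$. So the $D_i$ all equal some $D$, and $z_1+z_3=2z_2$ in $T_D$. The progression is therefore trivial.

**Step 2: the Fourier coefficients of $B_0$.** Fix $0\ne F\in\mathcal P$ and put
$$Z_D=\sum_{z\in T_D}\psi(L_{D,z}(F)).$$
These variables are independent, and $|Z_D|\le q^2$. At most two polynomials $D\in\mathcal D$ divide $F$.

For every other $D$, the summand is a nontrivial character of $K$. A random affine map sends any two distinct points to a uniformly random pair of distinct points. Hence
$$\mathbb EZ_D=0,\qquad\mathbb E|Z_D|^2=|E|-\frac{|E|(|E|-1)}{q^2-1}\le q^2.$$
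These variances sum to at most $q^4$. Apply Bernstein's inequality to the real and imaginary parts, and take a union bound over $F$. With probability $1-o(1)$, we get $|\sum_DZ_D|=O(q^2\log q)$ for all $F\ne0$. Omitting the terms with $z=0$ changes each sum by at most $q^2$.

Fix an outcome satisfying the conclusions of both steps, and put $p_0=|B_0|/q^5=q^{-1-o(1)}$. For every character $\omega$ of $V$, including the trivial one,
$$\Big|\sum_{x\in V}(1_{B_0}(x)-p_0)\,\omega(x)\Big|=O(q^2\log q). \tag{7}$$

**Step 3: passing to $\mathbb Z_N$.** Choose a basis to identify $V$ with $\{0,\dots,q-1\}^5$, and define the injection
$$\iota(x)=\sum_{j=1}^5x_j(2q)^{j-1}\in\mathbb Z_N.$$
Adding two such numbers involves no carrying in base $2q$, and the sum is less than $(2q)^5\le N$. So $\iota(x)+\iota(x'')=2\iota(x')$ implies $x+x''=2x'$. Thus $A=\iota(A_0)$ has no nontrivial three-term progression.

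For any real $\alpha$, the function $y\mapsto e^{2\pi i\alpha y}$ on $\{0,\dots,q-1\}$ is a linear combination of characters of $\mathbb Z_q$. By the usual geometric-series bound, the absolute values of the coefficients sum to $O(\log q)$. Applying this in each of the five coordinates and using (7), we get
$$\Big|\sum_{x\in V}(1_{B_0}(x)-p_0)\,e^{2\pi i\xi\iota(x)/N}\Big|=O(q^2\log^6q)\qquad\text{for all }\xi\in\mathbb Z_N.$$

Let $B_1$ contain each element of $\mathbb Z_N\setminus\iota(V)$ independently with probability $p_0$. Since $p_0N=O(q^4)$, Bernstein's inequality and a union bound give a choice of $B_1$ with
$$\Big|\sum_{y\notin\iota(V)}(1_{B_1}(y)-p_0)\,e^{2\pi i\xi y/N}\Big|=O(q^2\log q)\qquad\text{for all }\xi\in\mathbb Z_N.$$

Put $B=\iota(B_0)\cup B_1$ and add the last two estimates. At $\xi=0$ they give $|B|=(1+o(1))p_0N$. Hence $p=N^{-1/5+o(1)}$ and $p^3N=q^{2-o(1)}$. At $\xi\ne0$ they bound the Fourier coefficient of $B$ by $O(q^2\log^6q)=p^{3-o(1)}N$. Finally,
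$$|A|=\big(\tfrac12+o(1)\big)p_0q^5\ge\big(\tfrac1{128}-o(1)\big)|B|\ge|B|/200.\qquad∎$$

## References

[A] N. Alon, Explicit Ramsey graphs and orthonormal labelings, *Electron. J. Combin.* 1 (1994), R12.

[ABSS] P. Allen, J. Böttcher, J. Skokan and M. Stein, Regularity inheritance in pseudorandom graphs, *Random Structures Algorithms* 56 (2020); arXiv:1606.01168.

[ACHKRS] N. Alon, A. Coja-Oghlan, H. Hàn, M. Kang, V. Rödl and M. Schacht, Quasi-randomness and algorithmic regularity for graphs with general degree distributions, *SIAM J. Comput.* 39 (2010).

[AK] N. Alon and N. Kahale, Approximating the independence number via the ϑ-function, *Math. Programming* 80 (1998).

[AN] N. Alon and A. Naor, Approximating the cut-norm via Grothendieck's inequality, *SIAM J. Comput.* 35 (2006).

[AS] N. Alon and A. Shapira, Testing subgraphs in directed graphs, *J. Comput. System Sci.* 69 (2004).

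[B] F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Nat. Acad. Sci. USA* 32 (1946).

[C1] D. Conlon, A sequence of triangle-free pseudorandom graphs, *Combin. Probab. Comput.* 26 (2017).

[C2] D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525 (2026).

[CFSZ] D. Conlon, J. Fox, B. Sudakov and Y. Zhao, The regularity method for graphs with few 4-cycles, *J. London Math. Soc.* 104 (2021).

[CFZ] D. Conlon, J. Fox and Y. Zhao, Extremal results in sparse pseudorandom graphs, *Adv. Math.* 256 (2014), 206–290.

[FK] A. Frieze and R. Kannan, Quick approximation to matrices and applications, *Combinatorica* 19 (1999).

[G] W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn–Banach theorem, *Bull. London Math. Soc.* 42 (2010). Numbering follows arXiv:0811.3103.

[HR] H. A. Helfgott and A. de Roton, Improving Roth's theorem in the primes, *Int. Math. Res. Not.* (2011).

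[K] S. Kopparty, Cayley graphs, lecture notes, Rutgers University, 2011.

[KRSS] Y. Kohayakawa, V. Rödl, M. Schacht and J. Skokan, On the triangle removal lemma for subgraphs of sparse pseudorandom graphs, in *An Irregular Mind*, Springer, 2010, 359–404.

[Pa] A. Pascadi, The sparse regularity method with Schatten norms and entropy, arXiv preprint.

[Pr] S. Prendiville, Four variants of the Fourier-analytic transference principle, arXiv:1509.09200.

[RTTV] O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, Dense subsets of pseudorandom sets, *Proc. FOCS* 2008.

[S] M. Simonovits, A method for solving extremal problems in graph theory, stability problems, in *Theory of Graphs (Tihany, 1966)*, Academic Press, 1968.

[SSV] B. Sudakov, T. Szabó and V. H. Vu, A generalization of Turán's theorem, *J. Graph Theory* 49 (2005).

[W] R. Wenger, Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s, *J. Combin. Theory Ser. B* 52 (1991).

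[Z] N. Zhang, The sparse regularity method for graphs with few even-cycle homomorphisms, arXiv:2610.35421 (2026).
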